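\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,a4wide}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\n}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathbf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Anisotropic minimal spheres via min-max methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Sacks--Uhlenbeck theorem to anisotropic area functionals. Let $\n$ be a closed manifold with $\pi_{2+k}(\n)\neq\{0\}$ for some $k\ge0$. If $\dim\n=3$, every smooth elliptic integrand, even or not, admits a stationary branched immersion of $\Sp^2$. In arbitrary codimension, every smooth even integrand satisfying the atomic condition admits a nonconstant, H\"older continuous, weakly conformal stationary sphere.
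\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the existence of spheres which are stationary for an anisotropic area
\[
 \mathcal F(u)\coloneqq\int_{\Sp^2}F(u,\partial_1u\wedge\partial_2u),\qquad u\colon\Sp^2\to\n .
\]
Here $\n$ is a closed connected Riemannian manifold of dimension $d\ge3$. The \emph{integrand} $F\colon\Lambda^2T\n\to[0,\infty)$ is positively $1$-homogeneous on the fibres, and smooth and positive off the zero section. In coordinates, for $P=(P_1,P_2)\in\R^{d\times2}$ of rank two, put $A(y,P)\coloneqq\partial_P[F(y,P_1\wedge P_2)]$, and put $A(y,0)\coloneqq0$. We call a map from a Riemann surface into $\n$ \emph{$F$-minimal} if it is continuous, belongs to $W^{1,2}_\loc$, is weakly conformal, and solves
\begin{equation}\label{eq:EL}
 \dv A(u,\nabla u)=F_y(u,\partial_1u\wedge\partial_2u)
\end{equation}
in the sense of distributions. For $d=3$, the integrand is \emph{elliptic} if its Hessian along the fibres is positive definite transversally to the radial direction. We do not require $F$ to be \emph{even}, that is, $F(y,-n)$ may differ from $F(y,n)$. We prove two existence theorems.

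\begin{theorem}\label{th:main}
Let $d=3$ and let $F$ be elliptic. If $\pi_{2+k}(\n)\ne\{0\}$ for some $k\ge0$, then there is a nonconstant $F$-minimal map $u\in C^{1,\alpha}(\Sp^2,\n)$, for some $\alpha>0$. It is a smooth immersion outside finitely many branch points.
\end{theorem}

In higher codimension we use the atomic condition of De Philippis, De Rosa and Ghiraldin \cite{DDG}. For even $F$ and a $2$-plane $V\subset T_y\n$ with orthonormal basis $P$, let $B_F(y,V)\coloneqq A(y,P)P^T$. The \emph{atomic condition} says that for every $y$ and every probability measure $\mu$ on the $2$-planes of $T_y\n$,
\begin{equation}\label{eq:AC}
 \operatorname{rank}\int B_F(y,V)\,d\mu(V)\ge2,\quad\text{with equality only if $\mu$ is a Dirac mass.}
\end{equation}
It characterizes the integrands for which Allard's rectifiability theorem holds \cite{DDG}. For examples in every codimension see \cite{DT}.

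\begin{theorem}\label{th:main2}
Let $d\ge3$ and let $F$ be even and satisfy \eqref{eq:AC}. If $\pi_{2+k}(\n)\ne\{0\}$ for some $k\ge0$, then there is a nonconstant $F$-minimal map $u\in W^{1,q}(\Sp^2,\n)$, for some $q>2$. In particular, $\n$ contains a nonzero $F$-stationary integral $2$-varifold.
\end{theorem}

For the area, these statements are due to Sacks and Uhlenbeck \cite{SU}. The topological hypothesis cannot be dropped, as manifolds of nonpositive curvature show.

Anisotropic min-max theory has so far been developed for hypersurfaces, in the framework of varifolds and even integrands; see the survey \cite{DR}. Closed stationary hypersurfaces, of uncontrolled topology, were constructed by De Philippis and De Rosa \cite{DD} and by De Philippis, De Rosa and Li \cite{DDL}. See \cite{JZ} for prescribed anisotropic mean curvature. The work closest to Theorem~\ref{th:main} is that of De Rosa, Halavati and Wang \cite{DHW}. In three-manifolds they obtain min-max surfaces with a genus bound, smooth except possibly at one point, and they remove this point under an ellipticity bound or a $C^3$-pinching condition. Their surfaces are embedded, which we do not claim for ours. On the other hand, Theorem~\ref{th:main} needs neither evenness nor any quantitative restriction on $F$. We know of no earlier min-max theorem for the class \eqref{eq:AC} in codimension greater than one. We do not address smoothness in that case; see \cite{DT,DFT} for regularity theorems for anisotropic varifolds.

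The classical parametric theory \cite[Chapter 9]{Mor}, \cite{HM} replaces $F$ by a \emph{dominance function}, an energy density which agrees with $F$ on conformal matrices. Dominance functions with good convexity properties are known only for restricted classes of integrands, and the mountain pass theorem of \cite{Jak} for discs requires a dominant area term. For general $F$ there is no convex energy at hand, and no monotonicity formula.

We get around this with the idea that Martino, Mazowiecka and Schikorra \cite{MMS} used to construct $n$-harmonic spheres. They perturb the energy so that its critical points are more integrable than the energy requires. The stability theorem of Iwaniec and Sbordone \cite{IS} turns this qualitative information into a uniform estimate wherever the energy is small, and it then suffices to extract a single bubble. Our starting observation is that this estimate uses only coercivity and growth, and no convexity. We therefore work with a nonconvex dominance function $G$, and with the perturbation
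\[
 \E_\tau(u)\coloneqq\int_{\Sp^2}G(u,\nabla u)+\frac{\tau^2}{2}|\Delta u|^2
\]
of the type introduced by Lamm \cite{L1}; see also \cite{CZ}. In \cite{MMS} strong convergence comes from the regularity theory of the $p$-Laplacian, which has no counterpart here. We use compensated compactness instead. For $d=3$ it rests on the determinant identity of Lemma~\ref{la:three}.

{\bf Outline.} In Section~\ref{s:prelim} we find min-max critical points of $\E_\tau$, and in Section~\ref{s:eps} we prove the uniform estimate. Section~\ref{s:comp} treats the limit $\tau\to0$ and the singularity at infinity of a bubble. Section~\ref{s:reg} supplies the regularity that we need, since the results of \cite{HM} do not cover our maps. The two theorems are proved in Section~\ref{s:main}.

{\bf Notation.} $B(x,r)$ is a disc in $\R^2=\mathbb C$, and $B_r=B(0,r)$. We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. Constants may depend on $\n$, on $F$ and on the compact set under consideration, but not on the perturbation parameters. An $\R^m$-valued $1$-form $Z_1dx^1+Z_2dx^2$ is identified with the matrix $(Z_1,Z_2)$.

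\section{Preliminaries: Critical points of the perturbed energy}\label{s:prelim}
Composing a Nash embedding with the covering map of a large flat torus, we may assume that $\n\subset\R^N$ lies in a round sphere centred at $0$. Let $Q(y)$ be the orthogonal projection onto $T_y\n$ and $\mathrm{II}$ the second fundamental form. Every $W^{2,2}$ map into $\n$ satisfies
\begin{equation}\label{eq:sphere}
 |\nabla u|^2=-u\cdot\Delta u\lesssim|\Delta u|,\qquad (I-Q(u))\Delta u=\mathrm{II}(u)[\nabla u,\nabla u].
\end{equation}
Extend $F$ to an integrand on $\R^N$. For $P\in\R^{N\times2}$ define
\[
 H(P)\coloneqq P^TP-\tfrac12|P|^2I,\qquad G(y,P)\coloneqq\Big(F(y,P_1\wedge P_2)^2+\tfrac12|H(P)|^2\Big)^{1/2}.
\]
Note that $\frac12|H(P)|^2=\frac14|P|^4-|P_1\wedge P_2|^2$. Thus $G\approx|P|^2$, and $G$ is $C^{1,1}_\loc$, $2$-homogeneous in $P$ and invariant under rotations of the domain. At conformal matrices, that is, where $H(P)=0$, the functions $G$ and $F(y,P_1\wedge P_2)$ agree to first order. Under $P\mapsto P(I+tM)$, both $F^2$ and $|P_1\wedge P_2|^2$ are multiplied by $\det(I+tM)^2$. Differentiating at $t=0$ gives
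\begin{equation}\label{eq:T}
 T(y,P)\coloneqq P^TG_P-G\,I=\frac{|P|^2}{2G}H(P).
\end{equation}

Fix $k\geq 0$ with $\pi_{2+k}(\n)\neq\{0\}$. Consider continuous maps $\Phi$ from the closed unit ball of $\R^k$ into the Hilbert manifold $W^{2,2}(\Sp^2,\n)$ such that $\Phi(t)$ is a constant map whenever $|t|=1$. Through $(x,t)\mapsto(\sqrt{1-|t|^2}\,x,t)$, each of them induces a map $\Sp^{2+k}\to\n$. Let $\Gamma\neq\emptyset$ be the set of those $\Phi$ for which this map is not null-homotopic, and put
\[
 \beta_\tau\coloneqq\inf_{\Phi\in\Gamma}\ \max_{|t|\le1}\ \E_\tau(\Phi(t)).
\]

\begin{lemma}\label{la:beta}
The function $\tau\mapsto\beta_\tau$ is nondecreasing on $[0,\infty)$, and $\beta_0>0$.
\end{lemma}
\begin{proof}
Monotonicity is clear. By Poincar\'e's inequality, the mean of $\Phi(t)$ over any geodesic ball of radius $r\in(0,\pi]$ lies within $C\|\nabla\Phi(t)\|_{L^2}$ of $\n$. If $\max_t\E_0(\Phi(t))$ is small, we can project these means to $\n$. As $r$ runs from $0$ to $\pi$, this deforms the induced map on $\Sp^{2+k}$ to one which depends only on $t$. Such a map is null-homotopic, so $\Phi\notin\Gamma$.
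\end{proof}

\begin{theorem}\label{th:minmax}
There are $\tau_j\to0^+$ and critical points $u_j$ of $\E_{\tau_j}$ with
\[
 C^{-1}\le\int_{\Sp^2}|\nabla u_j|^2\le C,\qquad \tau_j\|\Delta u_j\|_{L^2(\Sp^2)}\to0 .
\]
\end{theorem}
\begin{proof}
For $\tau>0$ the $C^1$ functional $\E_\tau$ satisfies the Palais--Smale condition. Indeed, a Palais--Smale sequence has a subsequence $w_i$ converging to some $w$ weakly in $W^{2,2}$ and strongly in $W^{1,4}$. The tangent fields $\varphi_i=Q(w_i)(w_i-w)$ tend to $0$ in $W^{1,4}$, and $\Delta\varphi_i-\Delta(w_i-w)\to0$ in $L^2$ by \eqref{eq:sphere}. Testing with $\varphi_i$ gives $\int\Delta w_i\cdot\Delta(w_i-w)\to0$, hence strong convergence.

We now use Struwe's monotonicity trick \cite{Str}, as in \cite{L2}. Suppose that $\beta$ is differentiable at $\tau>0$. Let $\delta_i\to0^+$ and choose $\Phi_i\in\Gamma$ with $\max_t\E_{\tau+\delta_i}(\Phi_i(t))\le\beta_{\tau+\delta_i}+\delta_i$. Let $\Sigma_i$ be the set of slices $w=\Phi_i(t)$ with $\E_\tau(w)\ge\beta_\tau-\delta_i$. For large $i$ and $w\in\Sigma_i$,
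\[
 \tau\int|\Delta w|^2\le\frac{\E_{\tau+\delta_i}(w)-\E_\tau(w)}{\delta_i}\le\beta'_\tau+3 .
\]
Suppose that, for some $\kappa>0$ and all large $i$, we had $\|d\E_\tau\|\ge\kappa$ on the $\kappa$-neighbourhood of $\Sigma_i$. A pseudo-gradient flow supported in that neighbourhood would fix the constant maps, never increase $\E_\tau$, and lower it on $\Sigma_i$ by an amount independent of $i$. For large $i$ it would push $\Phi_i$ below the level $\beta_\tau$, which is impossible.

By the Palais--Smale condition there is therefore a critical point $u$ with $\E_\tau(u)=\beta_\tau$ and $\tau^2\int|\Delta u|^2\le\tau(\beta'_\tau+3)$. As $\beta'\in L^1(0,1)$, we can choose $\tau_j\to0$ with $\tau_j\beta'_{\tau_j}\to0$. The energy bounds follow from Lemma~\ref{la:beta}.
\end{proof}

For $p\in\Sp^2$ let $\iota_p\colon\R^2\to\Sp^2$ be an orientation preserving inverse stereographic projection with $\iota_p(0)=p$. Let $u$ be a critical point of $\E_\tau$, let $0<\rho\le1$, and set
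\begin{equation}\label{eq:rescale}
 v(x)\coloneqq u(\iota_p(\rho x)),\quad \theta\coloneqq\frac{\tau}{2\rho},\quad m\coloneqq(1+\rho^2|x|^2)^2,\quad W\coloneqq\big(|\nabla v|^2+\theta^2|\Delta v|^2\big)^{1/2}.
\end{equation}
The $G$-term is conformally invariant, and $\tau^2\int_{\Sp^2}|\Delta u|^2=\theta^2\int_{\R^2}m|\Delta v|^2$. Writing $Q=Q(v)$, we get
\begin{equation}\label{eq:var}
 \int G_P\cdot\nabla(Q\varphi)+G_y\cdot Q\varphi+\theta^2m\,\Delta v\cdot\Delta(Q\varphi)=0\qquad\text{for }\varphi\in C_c^\infty(\R^2,\R^N).
\end{equation}
For a continuous weakly conformal $W^{1,2}_\loc$ map, \eqref{eq:var} with $\theta=0$ is equivalent to \eqref{eq:EL}. Put $\mathsf A\coloneqq QG_P(v,\nabla v)$. Expanding \eqref{eq:var} and using \eqref{eq:sphere}, we find
\begin{equation}\label{eq:outer}
 \dv\mathsf A=\theta^2\Delta(mQ\Delta v)+\theta\dv R_1+R_0,\qquad |R_1|\lesssim\theta|\Delta v||\nabla v|,\quad|R_0|\lesssim W^2 .
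\end{equation}

Let $\theta>0$. Viewed as a Poisson equation, \eqref{eq:outer} gives $mQ\Delta v\in W^{1,r}_\loc$ for $r<2$. By \eqref{eq:sphere}, $v\in W^{2,r}_\loc$ for all $r<\infty$, and a second application gives $v\in W^{3,r}_\loc$. We may thus take $\varphi=X\cdot\nabla v$ in \eqref{eq:var}, for $X\in C_c^\infty(\R^2,\R^2)$. Integrating the terms $X\cdot\nabla G$ and $mX\cdot\nabla|\Delta v|^2$ by parts, we obtain
\begin{equation}\label{eq:inner}
\begin{gathered}
 \dv T(v,\nabla v)=\theta\Delta S_2+\dv S_1+S_0,\\
 |S_2|\lesssim\theta|\nabla^2v||\nabla v|,\qquad|S_1|+|S_0|\lesssim\theta^2|\nabla^2v|^2 .
\end{gathered}
\end{equation}

\section{An \texorpdfstring{$\eps$}{epsilon}-regularity theorem without convexity}\label{s:eps}
The results of this section hold for every integrand $F$.

\begin{theorem}\label{th:eps}
There are $q\in(2,3)$ and $\eps_0>0$ with the following properties.
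\begin{enumerate}
\item Let $u$ be a critical point of $\E_\tau$ and let $0<\tau/2\le\rho\le1$. If the function $W=W_p$ of \eqref{eq:rescale} satisfies $\|W_p\|_{L^2(B_4)}\le\eps_0$ for every $p\in\Sp^2$, then $\|W_p\|_{L^q(B_R)}\le C(R)$ for all $p$ and $R$.
\item If $u\in W^{1,q}(B_1,\n)$ is $F$-minimal and $\|\nabla u\|_{L^2(B_1)}\le\eps_0$, then $\|\nabla u\|_{L^q(B_{1/8})}\le C$.
\end{enumerate}
\end{theorem}

We use the following case of \cite[Theorem 4]{IS}. Let $\mathcal T$ be a linear operator which is bounded on $L^r(\R^2,\R^\ell)$ for $\frac43\le r\le4$. Let $0<\sigma<1$, $q=2+\sigma$ and $q'=q/(q-1)$. Then
\begin{equation}\label{eq:IS}
 \|\mathcal T(|f|^\sigma f)\|_{L^{q'}}\le C\sigma\|f\|_{L^q}^{q-1}\qquad\text{if }f\in L^q\text{ and }\mathcal Tf=0,
\end{equation}
where $C$ depends only on the norms of $\mathcal T$. The next lemma adapts \cite[Lemma 3.2]{MMS} to an equation of mixed order.

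\begin{lemma}[A priori estimate]\label{la:apriori}
There are $q\in(2,3)$ and $C$ such that the following holds for all $\theta,\rho\in[0,1]$. If $v$ solves \eqref{eq:var} in $B_4$, $W\in L^q(B_4)$ and $\|W\|_{L^2(B_4)}\le\eps\le1$, then
\[
 \|W\|_{L^q(B_1)}\le C\eps\|W\|_{L^q(B_4)}+C .
\]
\end{lemma}
\begin{proof}
Write $\D\varphi\coloneqq(\nabla\varphi,\theta\Delta\varphi)$, so that $W=|\D v|$. Let $\eta\in C_c^\infty(B_2,[0,1])$ equal $1$ on $B_1$, and put $f\coloneqq\D(\eta v)=\eta\D v+\mathbf r$. Then $|\mathbf r|\lesssim1+\theta|\nabla v|$, and $\|\mathbf r\|_{L^4}\lesssim1$ by \eqref{eq:sphere}. With $q=2+\sigma$ to be chosen, set
\[
 X\coloneqq\|f\|_{L^q(\R^2)},\qquad Y\coloneqq\|W\|_{L^q(B_4)} .
\]
We may assume $X\ge1$.

Let $\mathcal H=\D(\D^*\D)^{-1}\D^*$. Its symbol at the frequency $\omega$ is the orthogonal projection onto the unit vector
\[
 (1+\theta^2|\omega|^2)^{-1/2}\big(i\omega/|\omega|,\,-\theta|\omega|\big).
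\]
By Mikhlin's theorem $\mathcal H$ is bounded on $L^r$, $1<r<\infty$, uniformly in $\theta$. Since $\mathcal Hf=f$, we can apply \eqref{eq:IS} to $I-\mathcal H$. This gives
\begin{equation}\label{eq:hodge}
 |f|^\sigma f=\D\varphi+\mathbf b,\qquad\|\D\varphi\|_{L^{q'}}\le CX^{q-1},\qquad\|\mathbf b\|_{L^{q'}}\le C\sigma X^{q-1}.
\end{equation}

Let $\mathbf A\coloneqq(\mathsf A,\theta m\Delta v)$. By homogeneity $\mathsf A\cdot\nabla v=2G$, so $\mathbf A\cdot\D v\gtrsim W^2$ and $|\mathbf A|\lesssim W$. Therefore
\[
 \eta\mathbf A\cdot f\ge c|f|^2-C|\mathbf r|^2,\qquad|\eta\mathbf A|\lesssim|f|+|\mathbf r| .
\]
Multiply the first inequality by $|f|^\sigma$ and integrate. By \eqref{eq:hodge},
\begin{equation}\label{eq:absorb}
 cX^q\le\Big|\int\eta\mathbf A\cdot\D\varphi\Big|+C\sigma X^q+CX^{q-2}.
\end{equation}
So far the constants do not depend on $\sigma$. We fix $\sigma$ with $C\sigma\le c/2$.

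Let $\frac1r=\frac1{q'}-\frac12=\frac12-\frac1q$. By the Sobolev and Calder\'on--Zygmund inequalities, $\varphi$ can be normalized so that $\|\varphi\|_{L^r}+\theta\|\nabla\varphi\|_{L^r}\lesssim X^{q-1}$. We test \eqref{eq:outer} with $\eta\varphi$, which is allowed by density because $W\in L^q$. By \eqref{eq:sphere}, $\theta|\Delta v-Q\Delta v|\lesssim\theta|\nabla v|^2\lesssim W$. Hence
\[
\begin{split}
 \Big|\int\eta\mathbf A\cdot\D\varphi\Big|&\lesssim\int_{B_2}\theta|\nabla v|^2|\D\varphi|+(W+W^2)(|\varphi|+\theta|\nabla\varphi|)\\
 &\lesssim\big(\theta\|\nabla v\|^2_{L^{2q}(B_2)}+1+\eps Y\big)X^{q-1},
\end{split}
\]
where we used H\"older's inequality with $\frac12+\frac1q+\frac1r=1$. The Gagliardo--Nirenberg inequality and interior $L^q$ estimates give
\[
 \theta\|\nabla v\|_{L^{2q}(B_2)}^2\lesssim\|\nabla v\|_{L^2(B_2)}\,\theta\|\nabla v\|_{W^{1,q}(B_2)}\lesssim\eps Y .
\]
Inserting these bounds in \eqref{eq:absorb}, we obtain $X\lesssim\eps Y+1$.
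\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:eps}]
(1) The number $M\coloneqq\sup_p\|W_p\|_{L^q(B_1)}$ is finite, since $u\in W^{2,q}(\Sp^2)$. The cap $\iota_p(B_{\rho R})$ is covered by $C(R)$ caps $\iota_{p'}(B_\rho)$, and on $B_R$ the conformal factor of $x\mapsto\iota_p(\rho x)$ lies between $2\rho/(1+R^2)$ and $2\rho$. Hence $\|W_p\|_{L^q(B_R)}\le C(R)M$. Lemma~\ref{la:apriori} now gives $M\le C\eps_0M+C$, and we take $C\eps_0\le\frac12$.

(2) Let $r_x=(1-|x|)/8$ and $M\coloneqq\sup_{x\in B_1}r_x^{1-2/q}\|\nabla u\|_{L^q(B(x,r_x))}<\infty$. The disc $B(x,4r_x)$ is covered by a bounded number of discs $B(x',r_{x'})$ with $r_{x'}\approx r_x$. Lemma~\ref{la:apriori} with $\theta=0$, applied to $u(x+r_x\,\cdot)$, again gives $M\le C\eps_0M+C$.
\end{proof}

\section{Compactness and removal of singularities}\label{s:comp}
In this section $F$ is as in Theorem~\ref{th:main} or as in Theorem~\ref{th:main2}, and $q$ is the exponent of Theorem~\ref{th:eps}.

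\begin{theorem}\label{th:comp}
Let $v_j\in W^{2,2}_\loc(\R^2,\n)$ solve \eqref{eq:var} with $\rho_j\le1$ and $\theta_j\to0^+$. Assume that $\nabla v_j$ is bounded in $L^2(\R^2)$, that $W_j$ is bounded in $L^q_\loc$, and that $\theta_j\Delta v_j\to0$ in $L^2(\R^2)$. Then a subsequence converges strongly in $W^{1,2}_\loc$ to an $F$-minimal map $v\in W^{1,q}_\loc(\R^2,\n)$ with $\nabla v\in L^2(\R^2)$.
\end{theorem}

\begin{theorem}\label{th:remove}
Every $F$-minimal map $v\in W^{1,q}_\loc(\R^2,\n)$ with $\nabla v\in L^2(\R^2)$ extends to an $F$-minimal map on $\Sp^2=\R^2\cup\{\infty\}$.
\end{theorem}

We write \eqref{eq:EL} as a first order system, in the spirit of \cite{DDKT}. Fix a chart of $\n$, and let $\mathcal C_y\subset\R^{d\times2}$ be the cone of matrices which are conformal for the metric at $y$. With $A=A(y,P)$, define $Z(y,P)\in\R^{2d\times2}$ by
\[
 Z_1\coloneqq(P_1,A_2),\qquad Z_2\coloneqq(P_2,-A_1).
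\]
If $u$ solves \eqref{eq:EL}, then the $1$-form $Z=Z(u,\nabla u)$ satisfies
\begin{equation}\label{eq:dZ}
 dZ=\big(0,-F_y(u,\partial_1u\wedge\partial_2u)\big)\,dx^1\wedge dx^2 .
\end{equation}

For $d=3$ we identify $P_1\wedge P_2$ with the Euclidean cross product $P_1\times P_2=J\nu$, where $J\ge0$ and $|\nu|=1$. Let $\xi=\xi(y,\nu)$ be the gradient of $F(y,\cdot)$ at $\nu$. Then $Z_i=(P_i,\xi\times P_i)$. So $Z$ takes values in the plane
\[
 \Pi(y,\nu)\coloneqq\{(e,\xi\times e):e\perp\nu\}\subset\R^6,
\]
and $Z_1\wedge Z_2=J\zeta(y,\nu)$, where $\zeta(y,\nu)\coloneqq(e,\xi\times e)\wedge(e',\xi\times e')$ for any $e,e'$ with $e\times e'=\nu$. We denote by $[\zeta_1,\zeta_2,\zeta_3]$ the product $\zeta_1\wedge\zeta_2\wedge\zeta_3\in\Lambda^6\R^6=\R$. It is symmetric in its three arguments.

\begin{lemma}\label{la:three}
Let $d=3$ and let $F$ be elliptic. For unit vectors $\nu_1,\nu_2,\nu_3$ put $\xi_i=\xi(y,\nu_i)$, $\zeta_i=\zeta(y,\nu_i)$ and $D_{ij}=\nu_i\cdot(\xi_i-\xi_j)$. Then
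\[
 [\zeta_1,\zeta_2,\zeta_3]=D_{12}D_{23}D_{31}+D_{13}D_{32}D_{21}\approx|\nu_1-\nu_2|^2|\nu_2-\nu_3|^2|\nu_3-\nu_1|^2 .
\]
\end{lemma}
\begin{proof}
We prove the identity for arbitrary vectors $\nu_i,\xi_i\in\R^3$; both sides are polynomials in them. A common translation of the $\xi_i$ preserves the $D_{ij}$, and so does $(\nu_i,\xi_i)\mapsto(M^{-T}\nu_i,M\xi_i)$ for $M\in SL(3)$. Both operations act on the $\zeta_i$ through a linear map of $\R^6$ of determinant one. We may thus assume $\xi_1=e_1$, $\xi_2=e_2$, $\xi_3=0$.

Write $\nu_1=\alpha$, $\nu_2=\beta$, $\nu_3=\gamma$, and let $a_1,a_2,a_3,b_1,b_2,b_3$ be the standard basis of $\R^6$. Then
\begin{align*}
 \zeta_1&=b_2\wedge(\alpha_1a_2-\alpha_2a_1+\alpha_1b_3)+\dots,\\
 \zeta_2&=b_1\wedge(\beta_2a_1-\beta_1a_2-\beta_2b_3)+\dots,\\
 \zeta_3&=\gamma_1\,a_2\wedge a_3+\gamma_2\,a_3\wedge a_1+\gamma_3\,a_1\wedge a_2,
\end{align*}
where the omitted terms contain neither $b_1$ nor $b_2$. The product is $-(\alpha_1-\alpha_2)\beta_2\gamma_1-\alpha_1\gamma_2(\beta_2-\beta_1)$, which is the stated expression.

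By ellipticity, $F(y,\cdot)-c|\cdot|$ and $C|\cdot|-F(y,\cdot)$ are convex. Hence $D_{ij}=F(y,\nu_i)-\xi_j\cdot\nu_i\approx1-\nu_i\cdot\nu_j$.
\end{proof}

Let $\mathcal K\subset\Lambda^2\R^{2d}$ be the closed cone $\bigcup_{X\in\R^d}\Lambda^2(\R X\times\R^d)$.

\begin{lemma}\label{la:rigid}
Let $y$ be a point of the chart.
\begin{enumerate}
\item If a probability measure $\lambda$ on $\mathcal C_y$ with finite second moment satisfies $\int Z_1\wedge Z_2\,d\lambda=\int Z_1\,d\lambda\wedge\int Z_2\,d\lambda$, then $\lambda$ is a Dirac mass.
\item There is a neighbourhood $U$ of $y$ such that the convex hull of
\[
 \{(Z_1\wedge Z_2)(y',P):y'\in U,\ P\in\mathcal C_{y'},\ |P|=1\}
\]
has positive distance from $\mathcal K$.
\end{enumerate}
\end{lemma}
\begin{proof}
The block of $Z_1\wedge Z_2$ which mixes the two factors of $\R^d\times\R^d$ is $-PA^T$.

(1) Assume $\lambda\ne\delta_0$. The mixed block of the hypothesis reads
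\begin{equation}\label{eq:mixed}
 \int AP^Td\lambda=\Big(\int A\,d\lambda\Big)\Big(\int P\,d\lambda\Big)^T .
\end{equation}
This matrix has rank at most two. So under \eqref{eq:AC}, almost all $P\neq0$ span the same plane. In the elliptic case with $d=3$ we use instead that the square of a simple bivector vanishes. For every unit vector $\nu_0$ this gives
\[
 \iint J(P)J(P')\,[\zeta(y,\nu(P)),\zeta(y,\nu(P')),\zeta(y,\nu_0)]\,d\lambda(P)\,d\lambda(P')=0 .
\]
By Lemma~\ref{la:three}, almost all $P\ne0$ span the same oriented plane.

In both cases $P=EM$, where $E$ is a fixed orthonormal pair and $M$ is a multiple of an orthogonal $2\times2$ matrix. Moreover, either $F$ is even or $\det M\ge0$. For $M\neq0$, homogeneity then gives $A(y,EM)=|\det M|\,A(y,E)M^{-T}=A(y,E)M$. The matrix $E^TA(y,E)$ is a positive multiple of $I$. The trace of \eqref{eq:mixed} therefore says $\int|M|^2d\lambda=|\int M\,d\lambda|^2$, and $\lambda$ is a Dirac mass.

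(2) By compactness it suffices to show that no convex combination $\bar\zeta$ of the given bivectors with $y'=y$ lies in $\mathcal K$. The mixed block of an element of $\mathcal K$ has rank at most one, which settles the case \eqref{eq:AC}. In the other case write $\bar\zeta=\sum c_i\zeta(y,\nu_i)$ with $c_i>0$ and distinct $\nu_i$. If $\bar\zeta\in\Lambda^2(\R X\times\R^3)$, then $[\bar\zeta,\bar\zeta,\bar\zeta]=0$. By Lemma~\ref{la:three} the sum has at most two terms, and their planes are independent. It follows that $\Pi(y,\nu_1)\subset\R X\times\R^3$. This is impossible, because the projection of $\Pi(y,\nu_1)$ to the first factor is two-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:comp}]
We may assume that $v_j\to v$ locally uniformly and weakly in $W^{1,q}_\loc$. All convergences below are local. Fix $s\in(2,q)$. By interpolation and elliptic estimates, $\theta_j\nabla^2v_j\to0$ in $L^s$. Let $f^*$ denote the mollification of $f$ at scale $\theta_j$, so that $\|f-f^*\|\lesssim\theta_j\|\nabla f\|$ and $\theta_j\|\nabla f^*\|\lesssim\|f\|$ in every $L^r$.

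\textsc{Step 1:} \underline{Conformality.} Let $T_j=T(v_j,\nabla v_j)$. By \eqref{eq:sphere}, $|\nabla T_j|\lesssim|\nabla v_j||\nabla^2v_j|$, so $T_j-T_j^*\to0$ in $L^{s/2}$. Mollifying \eqref{eq:inner}, we get
\[
 \dv T_j=\dv\big(T_j-T_j^*+\theta_j\nabla S_2^*+S_1^*\big)+S_0^*\to0\quad\text{in }W^{-1,s/2}.
\]
By \eqref{eq:T} the matrix $T_j$ is symmetric and trace free. Hence $\phi_j\coloneqq(T_j)_{11}-i(T_j)_{12}$ satisfies $\partial_{\bar z}\phi_j\to0$ in $W^{-1,s/2}$. By the interior estimate for $\partial_{\bar z}$, a subsequence of $\phi_j$ converges strongly in $L^{s/2}$ to an entire function. The limit vanishes, since $\phi_j$ is bounded in $L^1(\R^2)$. Thus $H(\nabla v_j)\to0$ in $L^1$.

\textsc{Step 2:} \underline{Strong convergence.} Mollifying \eqref{eq:outer} gives
\[
 \dv\mathsf A_j=\dv K_j+R_0^*,\qquad K_j\coloneqq\mathsf A_j-\mathsf A_j^*+\theta_j\nabla(\theta_jm_jQ\Delta v_j)^*+\theta_jR_1^* .
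\]
We have $|\nabla\mathsf A_j|\lesssim|\nabla^2v_j|$, and $\theta_j\|R_1^*\|_{L^2}\lesssim\|R_1\|_{L^1}$ by Young's convolution inequality. So $K_j\to0$ in $L^2$, while $R_0^*$ is bounded in $L^{q/2}$.

On a small disc write $v_j=\psi(w_j)$ and $v=\psi(w)$, where $\psi$ is a local parametrization of $\n$. Put $\hat A_j=D\psi(w_j)^T\mathsf A_j$. Then $\dv\hat A_j-\dv(D\psi(w_j)^TK_j)$ is bounded in $L^r$, with $\frac1r=\frac12+\frac1q<1$. The forms
\[
 Z^{(j)}\coloneqq\big(dw_j,\ \hat A_{j,2}\,dx^1-\hat A_{j,1}\,dx^2\big)
\]
are therefore bounded in $L^q$, and $dZ^{(j)}$ is precompact in $W^{-1,2}$. By the div-curl lemma of Murat and Tartar, their $2\times2$ minors commute with weak limits.

Let $(\lambda_x)$ be the Young measure of a subsequence of $\nabla w_j$; see \cite{Mu} for both tools. Since $q>2$, it represents the weak limits of all continuous functions of quadratic growth. By Step 1, $\lambda_x$ is supported in $\mathcal C_{w(x)}$. Now $Z^{(j)}$ is a fixed continuous function of $(w_j,\nabla w_j)$, which equals $Z(y,P)$ for $P\in\mathcal C_y$. So Lemma~\ref{la:rigid}(1) shows that $\lambda_x$ is a Dirac mass for a.e.\ $x$.

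Hence $v_j\to v$ in $W^{1,2}$, and $v$ is weakly conformal. The last term of \eqref{eq:var} is at most $C\theta_j^2\int_{\operatorname{supp}\varphi}(1+|\Delta v_j|^2)$, which tends to $0$. Thus $v$ is $F$-minimal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:remove}]
Consider the $F$-minimal map $u(z)=v(e^z)$ on $\R\times\Sp^1$, and let $e(t)\coloneqq\int_{\{t\}\times\Sp^1}|\nabla u|^2$, an integrable function. By Theorem~\ref{th:eps}(2), interpolation and Morrey's inequality,
\begin{equation}\label{eq:osc}
 \operatorname{diam}u([t,t+L]\times\Sp^1)\to0\quad\text{as }t\to\infty,\text{ for every }L>0.
\end{equation}
We claim that there are $\omega_0,C_1>0$ such that, for a.e.\ $t_1<t_2$ and $\Sigma=[t_1,t_2]\times\Sp^1$,
\begin{equation}\label{eq:neck}
 \omega\coloneqq\operatorname{diam}u(\Sigma)\le\omega_0\quad\Longrightarrow\quad\int_{t_1}^{t_2}e\le C_1\big(e(t_1)+e(t_2)\big).
\end{equation}
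If $\omega_0$ is small, $u(\Sigma)$ lies in one of finitely many coordinate neighbourhoods $U$ from Lemma~\ref{la:rigid}(2). In these coordinates let $\bar u(t)$ be the mean of $u$ over $\{t\}\times\Sp^1$, and set
\[
 X\coloneqq\bar u(t_2)-\bar u(t_1),\qquad Y\coloneqq\int_{\{t_2\}\times\Sp^1}Z\ \in\{0\}\times\R^d .
\]
For $i\le d$ and $l\le2d$, apply Stokes' theorem to $(u^i-\bar u^i(t_1))Z^l$. With \eqref{eq:dZ} and Poincar\'e's inequality on the two boundary circles, this gives
\[
 \Big|\int_\Sigma Z^i\wedge Z^l-X^iY^l\Big|\lesssim e(t_1)+e(t_2)+\omega\int_{t_1}^{t_2}e .
\]
So the distance from $\int_\Sigma Z_1\wedge Z_2\,dx$ to the set $(X,0)\wedge Y+\Lambda^2(\{0\}\times\R^d)\subset\mathcal K$ obeys the same bound. By Lemma~\ref{la:rigid}(2) this distance is at least $c\int_{t_1}^{t_2}e$. This proves \eqref{eq:neck}.

Let $L=4C_1$ and $E_i=\int_{iL}^{(i+1)L}e$. Choose $t_1$ and $t_2$ in the two adjacent intervals, at points where $e$ does not exceed its mean. For large $i$, \eqref{eq:osc} and \eqref{eq:neck} give $E_i\le\frac14(E_{i-1}+E_{i+1})$. Summing, we find $\sum_{l\ge i}E_l\le\frac12\sum_{l\ge i-1}E_l$, so $E_i$ decays exponentially. Thus $\int_0^\infty\sqrt e<\infty$, and the circular means of $u$ in $\R^N$ converge as $t\to\infty$. By \eqref{eq:osc}, $v$ is continuous at $\infty$. Since a point has zero capacity, $v\in W^{1,2}(\Sp^2)$ and \eqref{eq:EL} holds across $\infty$.
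\end{proof}

\section{Regularity of \texorpdfstring{$F$}{F}-minimal maps}\label{s:reg}
In this section $q>2$ is an exponent which may decrease from step to step.

\begin{theorem}\label{th:reg}
Every $F$-minimal map $u$ belongs locally to $W^{1,q}$ for some $q>2$. Suppose moreover that $d=3$, that $F$ is elliptic, and that $u$ is nonconstant on a connected domain. Then, in a complex coordinate centred at any given point,
\[
 \partial_zu=z^\ell\Psi(z)\qquad\text{with an integer }\ell\ge0,\quad\Psi\in W^{1,q},\quad\Psi(0)\ne0,
\]
and $u$ is a smooth immersion outside the discrete set $\{\nabla u=0\}$.
\end{theorem}

We recall two facts from \cite[Chapters 3--5]{AIM}. Let $\|\mu\|_{L^\infty}\le\kappa<1$ and let $q>2$ be close to $2$, depending on $\kappa$.
\begin{itemize}
\item[(B1)] Let $\mu$ and $\gamma\in L^q$ vanish outside a disc $B$, and let $\mathsf C$ and $\mathsf S$ be the Cauchy and Beurling transforms. Then $(I-\mu\mathsf S)^{-1}$ is bounded on $L^q$, uniformly in $\mu$, and $s=\mathsf C(I-\mu\mathsf S)^{-1}\gamma\in W^{1,q}(B)$ solves $s_{\bar z}-\mu s_z=\gamma$.
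\item[(B2)] A nonconstant $W^{1,2}_\loc$ solution of $f_{\bar z}=\mu f_z$ has the form $h\circ\chi$, with $h$ holomorphic and $\chi\in W^{1,q}_\loc$ a quasiconformal homeomorphism of the plane. In particular $df\ne0$ a.e., $f$ has a positive local index at every point, and the argument principle holds. Quasiconformal changes of variables preserve $W^{1,2}_\loc$.
\end{itemize}
The proof combines the similarity principle of Bers and Vekua with local foliations by stationary surfaces. The use of a whole family of quasiregular maps is inspired by \cite{AN}. The quasiconformality of the Gauss map is classical for smooth surfaces, see \cite{Sim}.

\begin{proof}[Proof of Theorem~\ref{th:reg}]
Test \eqref{eq:EL} with $\eta^2(u-\bar u)$ on small discs, where $\eta$ is a cutoff function and $\bar u$ the mean. We have $A\cdot\nabla u=2F\approx|\nabla u|^2$, and the right-hand side can be absorbed because $u$ is continuous. The resulting Caccioppoli inequality and Gehring's lemma give the first claim.

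Now let $d=3$ and let $F$ be elliptic. We work on a small disc $B$ centred at $0$, in a chart with $u(0)=0$. Write $\partial_1u\times\partial_2u=J\nu$; by conformality $J\approx|\nabla u|^2$.

\textsc{Step 1:} \underline{Foliations.} Consider graphs over the unit disc, oriented upwards or downwards, which are stationary for the integrand $F(ry,n)$ and have boundary values $c+a\cdot x$. They solve a scalar elliptic equation. For $r=0$ the affine functions are solutions, and the linearized Dirichlet problem at $0$ is invertible. The implicit function theorem in $C^{4,1/2}$ gives solutions depending smoothly on small $(r,a,c)$. Fix a small $r>0$. For each small $a$ these graphs foliate a fixed neighbourhood of $0$ as $c$ varies.

Scaling back, we obtain unit vector fields $\nu^a_\pm(y)$ near $y=0$, close to $\pm e_3$ and of class $C^2$ in $(a,y)$. Each of them is the oriented normal of a foliation by $F$-stationary surfaces, and $a\mapsto\nu_\pm^a(y)$ is a diffeomorphism from a small disc onto an open subset of $\Sp^2$. We shrink $B$ so that these fields are defined near $u(\overline B)$.

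\textsc{Step 2:} \underline{Quasiregular projections.} For $p=(a,b)$ let $\zeta_+=\zeta(y,\nu_+^a(y))$ and $\zeta_-=\zeta(y,\nu_-^b(y))$, and let $\Pi_\pm$ be the corresponding planes. Choose linear maps $\pi_p(y)\colon\R^6\to\R^2=\mathbb C$, of class $C^2$ in $(p,y)$, with kernel $\Pi_+\oplus\Pi_-$ and
\[
 \det(\pi_pX,\pi_pY)=[X\wedge Y,\zeta_+,\zeta_-].
\]
Put $\alpha_p\coloneqq\pi_p(u)Z$ and $\delta_p\coloneqq|\nu-\nu_+^a(u)|\,|\nu-\nu_-^b(u)|$. The choice of the kernel and Lemma~\ref{la:three} give
\begin{equation}\label{eq:qr}
 |\alpha_p|\lesssim\delta_p|\nabla u|,\qquad\det\alpha_p\approx\delta_p^2|\nabla u|^2 .
\end{equation}
By \eqref{eq:dZ}, $d\alpha_p=h_p(u,\nu)J\,dx^1\wedge dx^2$, where for $e\times e'=\nu$
\[
 h_p(y,\nu)=(\partial_e\pi_p)(e',\xi\times e')-(\partial_{e'}\pi_p)(e,\xi\times e)-\pi_p(0,F_y(y,\nu)).
\]
The same formula holds for parametrizations of the leaves of the two foliations, and for these $\alpha_p\equiv0$. So $h_p(y,\cdot)$ vanishes at $\nu_+^a(y)$ and at $\nu^b_-(y)$. Consequently $|d\alpha_p|\lesssim\delta_p|\nabla u|^2\lesssim|\nabla u||\alpha_p|$.

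We can therefore write
\[
 \alpha_p=\alpha_p'\,(dz+\mu_p\,d\bar z),\qquad d\alpha_p=\gamma_p\alpha_p'\,d\bar z\wedge dz,\qquad|\mu_p|\le\kappa<1,\quad|\gamma_p|\lesssim|\nabla u|,
\]
with $\mu_p=\gamma_p=0$ outside $B$ and wherever $\alpha_p=0$. Let $s_p$ be given by (B1). Then $ds_p\wedge\alpha_p=d\alpha_p$, so there is $f_p\in W^{1,q}(B)$ with
\[
 df_p=e^{-s_p}\alpha_p,\qquad f_p(0)=0,\qquad (f_p)_{\bar z}=\mu_p(f_p)_z .
\]

The set $\mathcal P\coloneqq\{p:\alpha_p\not\equiv0\}$ is open. By \eqref{eq:qr} it is nonempty if $u$ is nonconstant on $B$, and then $\nabla u\ne0$ a.e.\ in $B$ by (B2). So near every point either $u$ is constant or $\nabla u\neq0$ a.e. By connectedness the second alternative holds everywhere. If $p_i\to p\in\mathcal P$, then $\mu_{p_i}\to\mu_p$ and $\gamma_{p_i}\to\gamma_p$ wherever $\alpha_p\ne0$, that is, a.e. By (B1) and dominated convergence, $s_p$ and $f_p$ depend continuously on $p\in\mathcal P$ in $W^{1,q}(B)$.

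\textsc{Step 3:} \underline{The normal omits two open sets.} Choose $p_0=(a_0,b_0)\in\mathcal P$ for which the local index $i_0$ of $f_{p_0}$ at $0$ is minimal. Take a disc $B'$ centred at $0$ and $\varrho>0$ such that $f_{p_0}\neq0$ on $\overline{B'}\setminus\{0\}$ and $|f_{p_0}|>2\varrho$ on $\partial B'$. For $p$ near $p_0$ we have $|f_p|>\varrho$ on $\partial B'$, with winding number $i_0$. By minimality, $0$ is the only zero of $f_p$ in $B'$.

Each component of $B'\cap\{|f_p|<\varrho\}$ is simply connected and is mapped properly onto $B_\varrho$. So there is only one component. On it $f_p$ is, up to homeomorphisms, a Blaschke product with a single zero, that is, a power. Hence there is a disc $\Omega$ centred at $0$ such that $f_p$ is locally injective on $\Omega\setminus\{0\}$ for all $p$ near $p_0$.

Fix $b=b_0$, and let $a$ range over a small closed disc $\overline U$ centred at $a_0$. Let $z\in\Omega\setminus\{0\}$ be an $L^q$-Lebesgue point of $\nabla u$ and $Z$ with $\nabla u(z)\ne0$. For each $a$, the function $f_p-f_p(z)$ has winding number one on a small circle around $z$, and this persists for nearby $a$. By compactness of $\overline U$, for all small $t>0$,
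\begin{equation}\label{eq:inj}
 f_p(z+t)\ne f_p(z)\qquad\text{for all }a\in\overline U .
\end{equation}
The functions $e^{-s_p}\pi_p(u)$ are equicontinuous. Morrey's inequality thus gives, uniformly in $a\in\overline U$,
\[
 \frac{f_p(z+t)-f_p(z)}{t}\to e^{-s_p(z)}\,\pi_p(u(z))Z_1(z)\qquad\text{as }t\to0 .
\]
Suppose that $\nu(z)=\nu_+^{a_1}(u(z))$ for some $a_1\in U$. By \eqref{eq:qr}, the $C^1$ map $a\mapsto\pi_p(u(z))Z_1(z)$ has modulus comparable to $|a-a_1|$. It therefore has a single, nondegenerate zero, and its winding number on $\partial U$ is $\pm1$. The same is then true of the winding number of the difference quotient for small $t$, which contradicts \eqref{eq:inj}.

We argue in the same way for $b$. Write $\nu_+=\nu_+^{a_0}$ and $\nu_-=\nu_-^{b_0}$. After shrinking $\Omega$, there are a ball $O\supset u(\Omega)$ and $c>0$ with
\begin{equation}\label{eq:omit}
 |\nu(z)-\nu_\pm(y)|\ge c\qquad\text{for a.e.\ }z\in\Omega\text{ and all }y\in O .
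\end{equation}

\textsc{Step 4:} \underline{$\nu\in W^{1,2}_\loc(\Omega\setminus\{0\})$.} We fix $p=p_0$ and drop it from the notation. Near a point of $\Omega\setminus\{0\}$ we use the quasiconformal coordinate $w=f(z)$. Equation \eqref{eq:dZ} is invariant under this change, and $s\in W^{1,2}\cap L^\infty$. Now $\pi(u)Z=e^s\,dw$, so
\[
 Z=\mathcal Z(u,s,\nu),\qquad\text{where }\mathcal Z(y,s,\nu)\coloneqq\big(\pi(y)|_{\Pi(y,\nu)}\big)^{-1}\circ e^s .
\]
By \eqref{eq:omit} and Lemma~\ref{la:three}, $\mathcal Z$ is bounded and Lipschitz on the relevant set. In the new coordinate, $u$ is therefore Lipschitz and $dZ$ is bounded.

Fix $(y,s)$, and let $\nu,\nu'$ be unit vectors as in \eqref{eq:omit}, with bivectors $\zeta,\zeta'$. Put $X=\mathcal Z(y,s,\nu)$ and $Y=X-\mathcal Z(y,s,\nu')$. Then $X_1\wedge X_2=\lambda_0\zeta$ with $\lambda_0\approx1$. Since $Y$ takes values in $\Pi_+\oplus\Pi_-$, we have $Y_1\wedge Y_2\wedge\zeta_+=\lambda_1\,\zeta_-\wedge\zeta_+$ for some $\lambda_1\in\R$. Also $Y_1\wedge Y_2\wedge\zeta'=X_1\wedge X_2\wedge\zeta'$. Hence
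\[
 \lambda_1[\zeta_-,\zeta_+,\zeta']=\lambda_0[\zeta,\zeta_+,\zeta'],
\]
and $\lambda_1\approx|\nu-\nu'|^2$ by Lemma~\ref{la:three}. Define $\pi'(y)$ like $\pi(y)$, with $\zeta(y,e_1)$ in place of $\zeta_-$. Then
\begin{equation}\label{eq:elliptic}
 \det(\pi'Y)=\lambda_1[\zeta_-,\zeta_+,\zeta(y,e_1)]\approx|\nu-\nu'|^2,\qquad|\pi'Y|\lesssim|\nu-\nu'| .
\end{equation}

The form $\pi'(u)Z$ and its exterior derivative are bounded. So locally $\pi'(u)Z=d\phi+\omega$ with $\phi,\omega\in W^{1,2}$. Let $\delta_h$ denote the increment under translation by $h$, and let $r_h=|\delta_hu|+|\delta_hs|+|\delta_h\omega|$, so that $\|r_h\|_{L^2}\lesssim|h|$. By \eqref{eq:elliptic},
\[
 c|\delta_h\nu|^2\le\det(d\delta_h\phi)+Cr_h^2,\qquad|d\delta_h\phi|\lesssim|\delta_h\nu|+r_h .
\]
For a cutoff function $\eta$, integration by parts gives
\[
 \Big|\int\eta^2\det(d\delta_h\phi)\Big|\lesssim\int\eta|\nabla\eta||\delta_h\phi||d\delta_h\phi|\lesssim|h|\,\|\eta\,d\delta_h\phi\|_{L^2}.
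\]
Hence $\|\eta\,\delta_h\nu\|_{L^2}\lesssim|h|$. So $\nu\in W^{1,2}_\loc$ in the coordinate $w$, and thus also in the coordinate $z$.

\textsc{Step 5:} \underline{$\nu\in W^{1,q}_\loc(\Omega)$.} Almost everywhere we can write $d\nu=S\,du$ with an endomorphism $S$ of $\nu^\perp$. It is symmetric, because $d(\nu\cdot du)=0$. Let $F_{nn}$ be the Hessian of $F(u,\cdot)$ at $\nu$. We have
\[
 \partial_1\xi\times\partial_2u-\partial_2\xi\times\partial_1u=\tr(F_{nn}S)\,J\nu+O(J),
\]
so $|\tr(F_{nn}S)|\lesssim1$ by \eqref{eq:dZ}. Squaring this in an eigenbasis of $S$, we get $|S|^2\le-C\det S+C$.

Let $g$ be the composition of $\nu$ with an orientation reversing stereographic projection from $\nu_+(0)$. By \eqref{eq:omit}, $g$ is bounded, and $|\nabla g|^2\le C\det\nabla g+C|\nabla u|^2$. Thus $g_{\bar z}-\mu g_z=\gamma$ in $\Omega\setminus\{0\}$, with $\|\mu\|_{L^\infty}<1$ and $|\gamma|\lesssim|\nabla u|$. Subtracting the solution given by (B1) leaves a bounded solution of the homogeneous equation. By (B2) and Riemann's theorem on removable singularities, $g\in W^{1,q}_\loc(\Omega)$.

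\textsc{Step 6:} \underline{Branch points.} Let $R(y,\nu)$ be a matrix, smooth in $(y,\nu)$, which acts on $\nu^\perp$ as the positive rotation by a right angle for the metric of $\n$. With $R=R(u,\nu)\in W^{1,q}$, conformality means $\partial_2u=R\,\partial_1u$ and $\partial_1u=-R\,\partial_2u$. Hence
\[
 \Delta u=(\partial_2R)\,\partial_1u-(\partial_1R)\,\partial_2u,
\]
that is, $\partial_{\bar z}\partial_zu=M\partial_zu$ for a complex matrix $M\in L^q$. On a small disc $B_r$, the contraction principle gives a solution $\Xi\in W^{1,q}$ of $\Xi=I-\mathsf C(\Xi M\mathbf 1_{B_r})$ which is uniformly close to $I$. Then $\Xi\,\partial_zu$ is holomorphic and not identically zero. This is the asserted expansion, and it shows that $u\in C^{1,\alpha}$.

Near a point where $\nabla u\ne0$, the image of $u$ is a $C^{1,\alpha}$ graph which weakly solves a scalar elliptic equation with smooth coefficients. It is smooth by Schauder theory. In isothermal coordinates on this surface $u$ is holomorphic, hence smooth.
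\end{proof}

\section{Conclusion: Proof of Theorems~\ref{th:main} and~\ref{th:main2}}\label{s:main}
\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:main2}]
Let $\tau_j$ and $u_j$ be given by Theorem~\ref{th:minmax}, and let $\delta_j\coloneqq\tau_j\|\Delta u_j\|_{L^2}\to0$. Fix $\eps\in(0,\eps_0]$ with $\int_{\Sp^2}|\nabla u_j|^2\ge\eps^2$ for all $j$. As in \cite[Section 4]{MMS}, we select a scale with the concentration function
\[
 \Theta_j(\rho)\coloneqq\max_{p\in\Sp^2}\int_{\iota_p(B_{4\rho})}|\nabla u_j|^2 .
\]
It is continuous and $\Theta_j(0)=0$. Since $\iota_p(B_4)$ contains a hemisphere, $\Theta_j(1)\ge\eps^2/2$. Choose $\rho_j\in(0,1]$ with $\Theta_j(\rho_j)=\eps^2/2$, and a point $p_j$ at which the maximum is attained. Define $v_j$, $\theta_j$ and $W_j$ by \eqref{eq:rescale}. The argument is the same whether or not $\rho_j\to0$.

We have $\theta_j\|\Delta v_j\|_{L^2(\R^2)}\le\delta_j$. By \eqref{eq:sphere},
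\[
 \frac{\eps^2}2=\int_{B_4}|\nabla v_j|^2\lesssim\|\Delta v_j\|_{L^2(B_4)}\le\frac{\delta_j}{\theta_j},
\]
so $\theta_j\to0$. For large $j$ and any centre $p$, the rescaling of $u_j$ at scale $\rho_j$ satisfies
\[
 \|W_p\|^2_{L^2(B_4)}\le\frac{\eps^2}2+\delta_j^2\le\eps_0^2 .
\]
By Theorem~\ref{th:eps}(1), $W_j$ is bounded in $L^q_\loc(\R^2)$. By Theorem~\ref{th:comp}, a subsequence of $v_j$ converges strongly in $W^{1,2}_\loc$ to an $F$-minimal map $v$ of finite energy. It is nonconstant, because $\int_{B_4}|\nabla v|^2=\eps^2/2$.

By Theorem~\ref{th:remove}, $v$ extends to an $F$-minimal map $u\colon\Sp^2\to\n$. By Theorem~\ref{th:reg}, $u\in W^{1,q}(\Sp^2,\n)$, possibly for a smaller $q>2$. The area formula shows that the image of $u$, counted with multiplicity, is a nonzero integral varifold. Testing \eqref{eq:EL} with $X\circ u$, for vector fields $X$ on $\n$, shows that this varifold is $F$-stationary. This proves Theorem~\ref{th:main2}.

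If $d=3$ and $F$ is elliptic, Theorem~\ref{th:reg} also shows that $u\in C^{1,\alpha}$ and that $u$ is a smooth immersion outside a closed discrete set of branch points. This set is finite since $\Sp^2$ is compact, which proves Theorem~\ref{th:main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} G. Alessandrini and V. Nesi. Beltrami operators, non-symmetric elliptic equations and quantitative Jacobian bounds. \emph{Ann. Acad. Sci. Fenn. Math.} 34 (2009).
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin. \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}. Princeton University Press, 2009.
\bibitem{CZ} D. R. Cheng and X. Zhou. Existence of constant mean curvature 2-spheres in Riemannian 3-spheres. \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{DDKT} C. De Lellis, G. De Philippis, B. Kirchheim and R. Tione. Geometric measure theory and differential inclusions. arXiv:1910.00335.
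\bibitem{DD} G. De Philippis and A. De Rosa. The anisotropic min-max theory: existence of anisotropic minimal and CMC surfaces. arXiv:2205.12931.
\bibitem{DDG} G. De Philippis, A. De Rosa and F. Ghiraldin. Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies. \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{DDL} G. De Philippis, A. De Rosa and Y. Li. Existence and regularity of min-max anisotropic minimal hypersurfaces. arXiv:2409.15232.
\bibitem{DR} A. De Rosa. Lectures on existence and regularity of anisotropic minimal surfaces. arXiv:2608.10275.
\bibitem{DFT} A. De Rosa, B. Firester and R. Tsiamis. Regularity of varifolds with bounded anisotropic first variation. arXiv:2609.20459.
\bibitem{DHW} A. De Rosa, A. Halavati and L. Wang. Min-max construction of anisotropic minimal surfaces with genus bound. arXiv:2606.30098.
\bibitem{DT} A. De Rosa and R. Tione. Regularity for graphs with bounded anisotropic mean curvature. \emph{Invent. Math.} 230 (2022).
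\bibitem{HM} S. Hildebrandt and H. von der Mosel. Plateau's problem for parametric double integrals. I. Existence and regularity in the interior. \emph{Comm. Pure Appl. Math.} 56 (2003).
\bibitem{IS} T. Iwaniec and C. Sbordone. Weak minima of variational integrals. \emph{J. Reine Angew. Math.} 454 (1994).
\bibitem{Jak} R. Jakob. Unstable extremal surfaces of the ``Shiffman functional''. \emph{Calc. Var. Partial Differential Equations} 21 (2004).
\bibitem{JZ} X. Jiao and W. Zou. Min--max theory for surfaces with prescribed anisotropic mean curvature. arXiv:2611.39318.
\bibitem{L1} T. Lamm. Fourth order approximation of harmonic maps from surfaces. \emph{Calc. Var. Partial Differential Equations} 27 (2006).
\bibitem{L2} T. Lamm. Energy identity for approximations of harmonic maps from surfaces. \emph{Trans. Amer. Math. Soc.} 362 (2010).
\bibitem{MMS} D. Martino, K. Mazowiecka and A. Schikorra. Existence of nontrival $n$-harmonic maps via min-max methods. arXiv:2601.05700.
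\bibitem{Mor} C. B. Morrey. \emph{Multiple integrals in the calculus of variations}. Springer, 1966.
\bibitem{Mu} S. M\"uller. Variational models for microstructure and phase transitions. In \emph{Lecture Notes in Math.} 1713. Springer, 1999.
\bibitem{SU} J. Sacks and K. Uhlenbeck. The existence of minimal immersions of 2-spheres. \emph{Ann. of Math.} 113 (1981).
\bibitem{Sim} L. Simon. A H\"older estimate for quasiconformal maps between surfaces in Euclidean space. \emph{Acta Math.} 139 (1977).
\bibitem{Str} M. Struwe. \emph{Variational methods}. Fourth edition, Springer, 2008.
\end{thebibliography}
\end{document}
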